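\documentclass[final,1p,times]{elsarticle}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{frontmatter}
\title{Exponential Fermi Acceleration in Generic Convex Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A particle bouncing between two smoothly and periodically oscillating walls has bounded energy. We prove that in every dimension $d\geq2$ an open and dense set of periodically moving, strictly convex billiard tables has trajectories whose energy grows exponentially in time. The result holds in the $C^r$ categories, $3\leq r\leq\infty$, and in the real analytic category. We assume neither that the motion is small nor that the frozen billiards have a persistent horseshoe. The proof accumulates the changes of an adiabatic invariant along finite fragments of orbits which are homoclinic or heteroclinic to the diameters of the table.
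\end{abstract}
\end{frontmatter}

\section{Introduction}

Fermi \cite{Fe} proposed that cosmic rays gain their energy from repeated encounters with moving magnetic clouds. Ulam \cite{Ul} turned this into a question in dynamics: \emph{can a particle which bounces elastically inside a periodically moving container reach arbitrarily high speed?} To be precise, let $Q_t\subset\R^d$ be a bounded domain with $Q_{t+1}=Q_t$. The particle moves freely inside $Q_t$. When it meets the wall at a point with outer unit normal $\nu$, where the wall has normal velocity $U$, its velocity changes by the law
\begin{equation}\label{eq:law}
V^+=V^--2(V^-\cdot\nu-U)\,\nu .
\end{equation}

For $d=1$ and sufficiently smooth motion the answer is negative, because KAM curves confine the energy \cite{Pu,LL}. For $d\geq2$ invariant tori do not separate the phase space, and the question becomes a problem of Arnold diffusion over an unbounded range of energies. Moving convex tables in the plane were studied in \cite{KMKC}. Acceleration can still be absent, as it is for the breathing circle \cite{KC} (see \cite{LM} for recent work on this model). Loskutov, Ryabov and Akinshin \cite{LRA} conjectured that it occurs when the billiard in the frozen table is chaotic.

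The general rigorous result in this direction is due to Gelfreich and Turaev \cite{GT1,GT2}, and develops Mather's acceleration mechanism for geodesic flows (see \cite{BT,DLS}). They obtain exponential growth of energy when the frozen billiards have two hyperbolic periodic orbits, with a nonconstant ratio of lengths, which persist through the whole period together with transverse connections between them. Static convex billiards generically have horseshoes; see \cite{Ch} for the plane, and \cite{BDLGT} for higher dimensions in the $C^2$ topology. These results thus apply to small motions around a generic static table. Dettmann, Fain and Turaev \cite{DFT} proved acceleration for a class of perturbed ellipses. During a motion of finite amplitude, however, periodic orbits and their connections can be destroyed. To our knowledge it has remained open, even for $d=2$, whether a generic moving convex table accelerates particles.

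In this paper we prove that it does. In every dimension $d\geq2$, for an open and dense set of periodically moving strictly convex tables, smooth or analytic, there is a trajectory with
\[
|V(t)|\geq e^{\kappa t}\qquad\text{for all }t\geq0,
\]
where $\kappa>0$. In fact $\log|V(t)|$ can be made to follow any sufficiently large and slowly varying function of time. This is Theorem \ref{th:generic}. Growth faster than exponential is impossible.

Our method comes from the work of Capi\'nski, Gonzalez, Marco and Mireles James \cite{CGMM} on a priori chaotic maps. They measure the change of an action by a sum along a finite fragment of a homoclinic orbit, with an exponentially small tail. They then find two strips in a normally hyperbolic manifold on which the sum has opposite signs, travel between the strips by the inner dynamics, and shadow the resulting pseudo-orbit. For us the small parameter is the inverse speed and the inner dynamics is bouncing along a diameter. The action is the product of the speed and the diameter, and the strips are two short intervals of time.

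Three difficulties have to be overcome. First, the longest chord can jump during the period, so there is no single normally hyperbolic manifold. We pass from one diameter to the next along heteroclinic orbits. Second, the connecting orbits are not given. We obtain them by maximizing length, which is a classical idea (see \cite{BDR,Ch} for billiards). To make them transverse by an analytic perturbation we optimize over the orbit and the table simultaneously, with a quadratic penalty on the change of the table. Using convexity in the perturbation is in the spirit of Ma\~n\'e \cite{Ma}. Third, the shadowing theorem of \cite{GLS}, on which \cite{CGMM} relies, uses recurrence and gives no control of time. We replace it by a direct lemma, similar in nature to the estimates of \cite{GT1}.

Section \ref{sec:prel} introduces tables, connections and the shadowing lemma. Section \ref{sec:main} gives a criterion for acceleration, Theorem \ref{th:main}. In Section \ref{sec:generic} we verify the criterion for a dense set of tables. The shadowing lemma and the exponential upper bound are proved in the appendices.

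\section{Preliminaries}\label{sec:prel}

We fix $d\geq2$, and write $S$ for the unit sphere in $\R^d$ and $\T=\R/\Z$. A function on $S$ is identified with its extension which is positively homogeneous of degree one. The symbols $\nabla$ and $\nabla^2$ denote Euclidean derivatives of this extension, $\Hess$ is the Riemannian Hessian on $S$ or on $S\times S$, and a dot stands for $\partial_t$.

\subsection{Tables and frozen orbits}

\begin{definition}
A table is a function $h\in C^3(\T\times S)$ such that $\nabla^2h(t,\nu)$ is positive definite on $\nu^\perp$ for all $(t,\nu)$.
\end{definition}

Thus $h(t,\cdot)$ is the support function of a convex body $Q_t$ with positively curved boundary. The boundary point with normal $\nu$ is $X(t,\nu)=\nabla h(t,\nu)$. By homogeneity $X\cdot\nu=h$ and $\nabla^2h\,\nu=0$. The normal velocity of the wall is $U=\dot h=\dot X\cdot\nu$, so (\ref{eq:law}) says that $V-\dot X$ is mirrored in the tangent plane. The length of a chord,
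\[
\ell(t,\nu,\nu')=|X(t,\nu')-X(t,\nu)|,
\]
is $C^2$ for $\nu\neq\nu'$.

Let us freeze $t$ and omit it. For a sequence $(\nu_n)$ with distinct consecutive terms, let $v_n$ be the unit vector pointing from $X(\nu_n)$ to $X(\nu_{n+1})$, and let $z_n=v_{n-1}-v_n$. The sequence is a \emph{frozen orbit} if for all $n$
\begin{equation}\label{eq:frozen}
\partial_2\ell(\nu_{n-1},\nu_n)+\partial_1\ell(\nu_n,\nu_{n+1})=\nabla^2h(\nu_n)z_n=0 .
\end{equation}
By strict convexity this is equivalent to $z_n=|z_n|\nu_n\neq0$. A variation $\xi_n\in T_{\nu_n}S$ induces a variation $\zeta_n$ of $z_n$. We call $\xi$ a \emph{Jacobi field} if it solves the linearization of (\ref{eq:frozen}), that is, if
\begin{equation}\label{eq:jacobi}
\zeta_n-(\zeta_n\cdot\nu_n)\nu_n=|z_n|\,\xi_n\qquad\text{for all }n.
\end{equation}
The frozen billiard map is a local diffeomorphism, and both an orbit and a Jacobi field are determined by two consecutive terms. Jacobi fields form the kernel of the block tridiagonal matrix of the quadratic form
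\[
\cQ(\xi)=\sum_nq_n(\xi),\qquad q_n(\xi)=-\Hess\ell(\nu_n,\nu_{n+1})[(\xi_n,\xi_{n+1})].
\]

\subsection{Diameters and connections}

Let $w(t,\nu)=h(t,\nu)+h(t,-\nu)$ be the width. Let $D(t)=\max_\nu w(t,\nu)$, and let $E_t\subset S$ be the set where this maximum is attained. Then $D(t)$ is also the maximum of $\ell(t,\cdot,\cdot)$. It is attained exactly at the pairs $(e,-e)$ with $e\in E_t$, which we call \emph{diameters}. When counting diameters we identify $e$ and $-e$. At a diameter
\begin{equation}\label{eq:dotw}
\dot\ell(t,e,-e)=\dot w(t,e).
\end{equation}

A diameter is \emph{nondegenerate} if $\Hess\ell$ is negative definite there. This is equivalent to $\Hess w(e)<0$. Indeed, let $A_\pm$ be the restriction of $\nabla^2h(\pm e)$ to $e^\perp$. Then $\Hess w(e)=A_++A_--D\,\mathrm{Id}$. The second variation of $\ell$ under tangential displacements $x_\pm$ of the endpoints is
\[
|x_+-x_-|^2/D-x_+\cdot A_+^{-1}x_+-x_-\cdot A_-^{-1}x_-,
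\]
and its maximum for given $x=x_+-x_-$ is $|x|^2/D-x\cdot(A_++A_-)^{-1}x$.

\begin{definition}
Assume that all diameters at time $t$ are nondegenerate, and let $a,b\in E_t$. A connection from $a$ to $b$ is a frozen orbit $(\nu_n)_{n\in\Z}$, which does not run along a diameter, such that
\[
\lim_{n\to-\infty}(-1)^n\nu_n=a,\qquad\lim_{n\to+\infty}(-1)^n\nu_n=b.
\]
It is nondegenerate if $\cQ(\xi)\geq c\sum|\xi_n|^2$ for some $c>0$ and all finitely supported $\xi$. A chain from $a$ to $b$ is a finite list of nondegenerate connections, from $a=a_0$ to $a_1$, from $a_1$ to $a_2$, and so on, ending at $b$. For $a=b$ the list may be empty.
\end{definition}

From a connection from $a$ to $b$ we obtain one from $b$ to $a$ by reversing the index, and one from $-a$ to $-b$ by shifting the index by one. Both operations preserve nondegeneracy.

\begin{lemma}\label{lem:fragment}
A nondegenerate connection converges to its limits exponentially fast. Moreover there is a $c>0$ such that, for all large $N$ and all $\xi$,
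\[
\sum_{n=-N}^{N-1}q_n(\xi)\geq c\sum_{n=-N}^N|\xi_n|^2 .
\]
\end{lemma}

\begin{proof}
Along a nondegenerate diameter every $q_n$ is positive definite. A multiplier of modulus one would give a nonzero complex Jacobi field with $|\xi_{n+2}|=|\xi_n|$. Its truncation to $[-N,N]$ would have squared norm of order $N$ and bounded $\cQ$, which is impossible. So the diameter is a hyperbolic periodic orbit, and the first claim follows from the stable manifold theorem.

For the second claim let $\alpha_n=0$ for $|n|\leq N/2$ and $\alpha_{\pm N}=\pi/2$, with linear interpolation in between. Put $\xi'_n=\xi_n\cos\alpha_n$ and $\xi''_n=\xi_n\sin\alpha_n$. Then
\[
q_n(\xi)=q_n(\xi')+q_n(\xi'')+O(N^{-2})|\xi_n||\xi_{n+1}| .
\]
The sequence $\xi'$ vanishes at $\pm N$, so nondegeneracy applies to it. The sequence $\xi''$ is supported where the $q_n$ are uniformly positive definite. Since $|\xi'_n|^2+|\xi''_n|^2=|\xi_n|^2$, the claim follows.
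\end{proof}

\subsection{Collisions at high speed}\label{sec:collisions}

We describe a collision by its time $t$, its normal $\nu$, and $\sigma=\log|V-\dot X(t,\nu)|$. The last quantity is the same before and after the reflection. Put $\eps=e^{-\sigma}$.

Suppose that the next collision has normal $\nu'$, where $|\nu-\nu'|$ is bounded away from zero, and that $\eps$ is small. The time of flight $\eps L$ and the velocity $V=\dot X(t,\nu)+u/\eps$, with $|u|=1$, are determined by
\[
Lu=X(t+\eps L,\nu')-X(t,\nu)-\eps L\dot X(t,\nu).
\]
By the implicit function theorem $L$ and $u$ are $C^1$ functions of $(t,\eps,\nu,\nu')$, up to and including $\eps=0$. On arrival the velocity relative to the wall is $(u-\eps Z)/\eps$, where $Z=\dot X(t+\eps L,\nu')-\dot X(t,\nu)$. Define
\[
M=\frac1{2\eps}\log\left(1-2\eps\,u\cdot Z+\eps^2|Z|^2\right),\qquad u^{\rm in}=\frac{u-\eps Z}{|u-\eps Z|} .
\]
These functions are $C^1$ as well, and the next collision has $t'=t+\eps L$ and $\sigma'=\sigma+\eps M$. Finally set
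\[
\Phi(t,\eps,\nu,\nu',\nu'')=\nabla^2h(t,\nu')\left[u^{\rm in}(t,\eps,\nu,\nu')-u(t',\eps e^{-\eps M},\nu',\nu'')\right].
\]
For $\eps=0$ we have
\begin{equation}\label{eq:zero}
L=\ell,\qquad M=-\dot\ell,\qquad\Phi=\partial_2\ell(t,\nu,\nu')+\partial_1\ell(t,\nu',\nu'').
\end{equation}
The functions $L,M,\Phi$ depend continuously, in the $C^1$ norm, on $h\in C^3$.

The equation $\Phi=0$ says that the two unit vectors in the bracket have the same tangential part. One points outwards and the other inwards, so this is the law (\ref{eq:law}). For small $\eps$ the flight between the two collisions stays inside the table. Near its ends this follows from transversality. Elsewhere the frozen chord is at a positive distance from the wall, which moves only by $O(\eps)$.

\subsection{Shadowing}

\begin{definition}\label{def:pseudo}
Let $c>0$ and $0<\rho\leq\delta$. A pseudo-orbit of $h$ of length $m$ consists of points $\mu_0,\dots,\mu_m\in S$, reference times $\tau_0,\dots,\tau_{m-1}\in\R$ and tolerances $\delta_1,\dots,\delta_{m-1}\in[\rho,\delta]$ such that
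\begin{itemize}
\item[(i)] $|\mu_{n+1}-\mu_n|\geq c$ and $|\tau_n-\tau_{n-1}|\leq\delta$;
\item[(ii)] $|\Phi(\tau_n,0,\mu_{n-1},\mu_n,\mu_{n+1})|\leq\delta_n$ for $0<n<m$;
\item[(iii)] $-\sum_{n=0}^{m-1}\Hess\ell(\tau_n,\mu_n,\mu_{n+1})[(\xi_n,\xi_{n+1})]\geq c\sum|\xi_n|^2$ whenever $\xi_0=0$ and $\xi_m=0$.
\end{itemize}
\end{definition}

We shall shadow pseudo-orbits of $h$ by trajectories of any table $\tilde h$ whose functions $\tilde L,\tilde M,\tilde\Phi$ are within $\rho$ of $L,M,\Phi$ in the $C^1$ norm, on the set where consecutive normals are at least $c/2$ apart. We say that such a table is \emph{$\rho$-close} to $h$. All tables in some $C^3$ neighbourhood of $h$ have this property.

We do not know in advance that the collision times will match the reference times, or that the speed will stay large. We therefore truncate the equations. Put $\eps_n=\min(e^{-\sigma_n},\rho)$, let $[t]_n$ be the point of $[\tau_n-\delta_n,\tau_n+\delta_n]$ nearest to $t$, and consider
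\begin{align}
&(t_{n+1},\sigma_{n+1})=(t_n,\sigma_n)+\eps_n\,(\tilde L,\tilde M)(t_n,\eps_n,\nu_n,\nu_{n+1}),&&0\leq n<m,\label{eq:slow}\\
&\tilde\Phi([t_{n-1}]_n,\eps_{n-1},\nu_{n-1},\nu_n,\nu_{n+1})=0,&&0<n<m.\label{eq:fast}
\end{align}
By Section \ref{sec:collisions}, a solution close to the pseudo-orbit is a true trajectory of $\tilde h$ provided that
\begin{equation}\label{eq:inactive}
|t_{n-1}-\tau_n|\leq\delta_n\quad\text{and}\quad e^{-\sigma_n}\leq\rho\qquad\text{for all }n.
\end{equation}

\begin{lemma}\label{lem:shadow}
Given $h$ and $c$ there are $C,\delta_*>0$ and $\lambda\in(0,1)$ such that the following holds for $\rho\leq\delta\leq\delta_*$, for every $\tilde h$ which is $\rho$-close to $h$, and for every $(t_0,\sigma_0)$.
\begin{enumerate}
\item For each pseudo-orbit of length $m$ the system (\ref{eq:slow}--\ref{eq:fast}) has a solution with $\nu_0=\mu_0$, $\nu_m=\mu_m$ and
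\begin{equation}\label{eq:close}
|\nu_n-\mu_n|\leq C\sup_k\lambda^{|n-k|}\delta_k .
\end{equation}
\item If a second pseudo-orbit extends the first, then any two such solutions satisfy, for $n\leq m$,
\[
|\nu_n-\nu'_n|\leq C\delta\lambda^{m-n},\qquad|t_n-t'_n|+|\sigma_n-\sigma'_n|\leq\rho\lambda^{m-n}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
See \ref{app:shadow}.
\end{proof}

The second part allows us to choose each new piece of a pseudo-orbit after reading the current time and speed. Later choices hardly change this reading.

\section{Main results}\label{sec:main}

We first name the property that we want to prove.

\begin{definition}\label{def:acc}
A table is accelerating if there are $\kappa,C,\varphi_*>0$ such that for every $\kappa$-Lipschitz function $\varphi:[0,\infty)\to[\varphi_*,\infty)$ there is a trajectory, with finitely many collisions in each bounded time interval, for which
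\[
\big|\log|V(t)|-\varphi(t)\big|\leq C\qquad\text{for all }t\geq0 .
\]
\end{definition}

The following object takes the place of a normally hyperbolic manifold.

\begin{definition}
Let all diameters of $h$ be nondegenerate at all times. A route consists of
\begin{itemize}
\item[(i)] a finite nonempty set $\Theta\subset\T$;
\item[(ii)] a continuous choice $e(t)\in E_t$ for $t\notin\Theta$, with one-sided limits $e(\theta\pm0)$ at each $\theta\in\Theta$;
\item[(iii)] for each $\theta\in\Theta$, a chain at time $\theta$ from $e(\theta-0)$ to $e(\theta+0)$, called the transition at $\theta$.
\end{itemize}
\end{definition}

By the implicit function theorem, $e$ and $D=w(t,e(t))$ are $C^2$ on each component of $\T\setminus\Theta$, up to its ends. We define the \emph{gain} of a chord by
\begin{equation}\label{eq:gain}
\gamma(t,\nu,\nu')=\frac{\dot D(t)}{D(t)}\,\ell(t,\nu,\nu')-\dot\ell(t,\nu,\nu').
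\end{equation}
By (\ref{eq:dotw}) it vanishes on the diameter $\pm(e(t),-e(t))$. At $\theta\in\Theta$ it has one-sided limits $\gamma(\theta\pm0,\cdot,\cdot)$. For a chain $\Gamma$ at time $\theta$ we put
\[
G_N^\pm(\Gamma)=\sum_{\nu\in\Gamma}\ \sum_{n=-N}^{N-1}\gamma(\theta\pm0,\nu_n,\nu_{n+1}),
\]
where the first sum runs over the connections of $\Gamma$.

\begin{theorem}\label{th:main}
Assume that $h$ has a route, and that there are times $\theta_+,\theta_-\in\Theta$, possibly equal, such that
\begin{enumerate}
\item at time $\theta_+$ there is a chain $\Gamma_+$ from $e(\theta_++0)$ to itself with $\liminf_{N\to\infty}G_N^+(\Gamma_+)>0$;
\item at time $\theta_-$ there is a chain $\Gamma_-$ from $e(\theta_--0)$ to itself with $\limsup_{N\to\infty}G_N^-(\Gamma_-)<0$.
\end{enumerate}
Then all tables in a $C^3$ neighbourhood of $h$ are accelerating, with the same constants.
\end{theorem}

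\begin{remark}
If the diameter at time $\theta_\pm$ is unique, then $G_N^\pm$ converges exponentially fast. The assumptions then say that a finite sum along a homoclinic orbit dominates its tail, as in the conditions on the strips $S^\pm$ in \cite{CGMM}. If a chain visits other diameters, the limits may be infinite.
\end{remark}

\begin{remark}
Connections are needed only at finitely many times. No periodic orbit is required to survive for the whole period.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th:main}]
We regard $\Theta$ as a periodic subset of $\R$. Moving the origin of time slightly backwards if necessary, we assume that $0\notin\Theta$. Fix $g>0$ such that $\pm G_N^\pm(\Gamma_\pm)\geq g$ for all large $N$. We take a large even $N$ and put
\[
\eta=N^{-2},\qquad W_+=[\theta_+,\theta_++\eta)+\Z,\qquad W_-=[\theta_--\eta,\theta_-)+\Z .
\]
We then take $\rho$ very small, depending on $N$, and let $\tilde h$ be $\rho$-close to $h$. Constants denoted by $C$, and those in $O(\cdot)$, do not depend on $N$, $\rho$, $\tilde h$ or $\varphi$.

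\medskip\noindent\emph{Step 1. The pseudo-orbit.}
We use two kinds of blocks. The \emph{diameter block} with reference time $\tau$ is $(e,-e,e)$, where $e=e(\tau+0)$. The \emph{block of a chain} at time $\theta$ is the concatenation of the fragments $(\nu_{-N},\dots,\nu_N)$ of its connections, with reference time $\theta$. Whenever we concatenate two pieces, we replace the first point of the second piece by the last point of the first.

Start with $t_0=0$, $\sigma_0=\varphi(0)$ and the diameter block with reference time $0$. Once a finite pseudo-orbit has been built, choose a solution given by Lemma \ref{lem:shadow}. Let $\hat\sigma$ be its final value of $\sigma$, and let $\hat t$ be the largest of the final times of the solutions chosen so far. When $\hat t$ first enters $[k,k+1)$, $k\in\Z$, we assign to this period the sign $+$ if $\hat\sigma<\varphi(k)$, and the sign $-$ otherwise. We append the next block by the first of the following rules which applies.
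\begin{itemize}
\item[(a)] If $\hat t\geq\theta$ for some positive $\theta\in\Theta$ whose transition is nonempty and has not yet been used, append that transition.
\item[(b)] If the current period has sign $\pm$ and $\hat t\in W_\pm$, append the block of $\Gamma_\pm$. Its reference time is the lift of $\theta_\pm$ nearest to $\hat t$.
\item[(c)] Append the diameter block with reference time $\hat t$.
\end{itemize}

We check by induction that Definition \ref{def:pseudo} is satisfied at every stage. By (\ref{eq:slow}) and part 2 of Lemma \ref{lem:shadow}, each block increases $\hat t$ by $O(N\rho)$. By Lemma \ref{lem:fragment}, the ends of each fragment are within $\eta$ of the corresponding limits. Since $e$ is Lipschitz between consecutive points of $\Theta$, the endpoints and the reference times of consecutive pieces differ by $O(\eta)$. For two consecutive diameter blocks they differ by $O(N\rho)$. Hence (i) and (ii) hold with $\delta=C\eta$ and the tolerances
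\[
\delta_n=\begin{cases}\rho^{1/2}&\text{on a diameter block which follows a diameter block,}\\ \delta&\text{on all other blocks.}\end{cases}
\]
Here the index $n$ belongs to the block which contains the chord $(\mu_n,\mu_{n+1})$.

The quadratic form of each piece is positive definite with free ends, uniformly in $N$. This follows from Lemma \ref{lem:fragment} and from the nondegeneracy of the diameters, and it remains true when the first point is moved by $O(\eta)$. Adding these forms gives (iii). The constant $c$ does not depend on $N$, so $\delta\leq\delta_*$ for large $N$.

\medskip\noindent\emph{Step 2. The limit solution.}
By part 2 of Lemma \ref{lem:shadow} the chosen solutions converge term by term to an infinite solution $(t_n,\sigma_n,\nu_n)$ of (\ref{eq:slow}--\ref{eq:fast}), which satisfies (\ref{eq:close}). At the end of each block, $t_n$ and $\sigma_n$ are within $\rho$ of the values $\hat t$ and $\hat\sigma$ used there. Consequently $|t_{n-1}-\tau_n|$ is $O(N\rho)$ on diameter blocks and at most $\eta+O(N\rho)$ on the others. The first condition in (\ref{eq:inactive}) therefore holds.

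The lengths of the chords are bounded below, so (\ref{eq:slow}) gives
\begin{equation}\label{eq:lip}
C^{-1}\eps_n\leq t_{n+1}-t_n\leq C\eps_n,\qquad|\sigma_{n+1}-\sigma_n|\leq C(t_{n+1}-t_n).
\end{equation}
It follows that $t_n\to\infty$. Otherwise $\sigma_n$ would be bounded, and $\eps_n$ would be bounded below.

\medskip\noindent\emph{Step 3. The change of the action in one period.}
Let $J_n=\sigma_n+\log D(t_n)$. If $[t_n,t_{n+1}]$ does not meet $\Theta$, then (\ref{eq:zero}) and (\ref{eq:slow}) give
\begin{equation}\label{eq:dJ}
J_{n+1}-J_n=\eps_n\big(\gamma(t_n,\nu_n,\nu_{n+1})+O(\rho)\big).
\end{equation}
Consider a period with sign $+$. We divide its blocks into three groups.

The first group consists of the blocks which come within time $\rho^{1/2}$ of $\Theta$, of $\Z$, or of an end of $W_+$. Their total duration is $O(\rho^{1/2})$. By (\ref{eq:lip}) they change $J$ by $O(\rho^{1/2})$.

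The second group consists of the remaining blocks outside $W_+$. These are diameter blocks, and at least $C^{-1}\rho^{-1/2}$ collisions separate them from any index with tolerance $\delta$. By (\ref{eq:close}) their chords are within $O(\rho^{1/2})$ of the diameter on which $\gamma(t_n,\cdot,\cdot)$ vanishes. The sum of the $\eps_n$ over a period is bounded. By (\ref{eq:dJ}) this group also changes $J$ by $O(\rho^{1/2})$.

The third group consists of the remaining blocks inside $W_+$. All of them are copies of $\Gamma_+$, and their total duration is $\eta-O(\rho^{1/2})$. Along one copy we have $\eps_n=\eps(1+O(N\rho))$, where $\eps$ is the value at its start. Moreover $t_n$ lies to the right of the reference time, and both $t_n-\tau_n$ and $|\nu_n-\mu_n|$ are $O(\eta)$. By (\ref{eq:dJ}) the copy changes $J$ by
\[
\eps\big(G_N^+(\Gamma_+)+O(N\eta)+O(N^2\rho)\big)\geq\eps g/2,
\]
and it lasts at most $CN\eps$. So on this group $J$ grows at a mean rate of at least $g/(2CN)$.

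Let $\sigma(k)$ be the value of $\sigma_n$ at the first $n$ with $t_n\geq k$, and put $\kappa=g\eta/(4CN)$. Since $D$ is periodic, for small $\rho$ we obtain
\[
\kappa\leq\sigma(k+1)-\sigma(k)\leq C .
\]
For a period with sign $-$ the same argument gives $-C\leq\sigma(k+1)-\sigma(k)\leq-\kappa$.

\medskip\noindent\emph{Step 4. Conclusion.}
Let $\varphi$ be $\kappa$-Lipschitz, and put $s_k=\sigma(k)-\varphi(k)$, so that $s_0=0$. The value $\hat\sigma$ which determined the sign of the period $[k,k+1)$ differs from $\sigma(k)$ by $O(N\rho)$. In a period with sign $+$ we therefore have $s_k\leq1$ and $s_k\leq s_{k+1}\leq s_k+C$. In a period with sign $-$ we have $s_k\geq-1$ and $s_k-C\leq s_{k+1}\leq s_k$.

Hence $s_k$ is bounded, and (\ref{eq:lip}) gives $|\sigma_n-\varphi(t_n)|\leq C$ for all $n$. If $\varphi\geq\varphi_*:=C+\log(1/\rho)$, then the second condition in (\ref{eq:inactive}) holds, and our solution is a true trajectory of $\tilde h$. Its speed after the $n$-th collision is $e^{\sigma_n}+O(1)$, which completes the proof.
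\end{proof}

The exponential order of growth cannot be improved.

\begin{lemma}\label{lem:upper}
For every table there is a $C$ such that every trajectory with finitely many collisions in $[0,t]$ satisfies $|V(t)|\leq C(1+|V(0)|)e^{Ct}$.
\end{lemma}

\begin{proof}
See \ref{app:upper}.
\end{proof}

\section{Application to generic tables}\label{sec:generic}

Let $\cB$ be one of the following spaces:
\begin{itemize}
\item $C^r(\T\times S)$, where $r\geq3$ is an integer or $r=\infty$;
\item for a fixed $s>0$, the Banach space of real functions on $\T\times S$ with a bounded holomorphic extension to $\{|\operatorname{Im}t|<s\}\times\{\nu\in\mathbb{C}^d:\nu\cdot\nu=1,\ |\operatorname{Im}\nu|<s\}$, with the supremum norm.
\end{itemize}
The tables form an open subset of $\cB$.

\begin{theorem}[Generic Fermi acceleration]\label{th:generic}
For every $d\geq2$, the accelerating tables contain an open and dense subset of the set of all tables in $\cB$.
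\end{theorem}

\begin{remark}
The choice $\varphi(t)=\varphi(0)+\kappa t$ in Definition \ref{def:acc} gives exponential growth. Other choices give any slower exponential rate, bounded trajectories, and trajectories whose speed is unbounded but returns to a fixed range infinitely often.
\end{remark}

\begin{remark}
The theorem concerns the existence of trajectories. It says nothing about their measure or about the mean energy of an ensemble. Nor does it decide special families, such as rigid motions of a fixed body.
\end{remark}

By Theorem \ref{th:main} it is enough to show that its assumptions hold for a dense set of tables. Smooth tables are dense, so from now on all tables are $C^\infty$.

\subsection{Diameters of a generic table}

\begin{lemma}\label{lem:sard}
Every table can be approximated in $\cB$ by tables such that, for all $t$,
\begin{itemize}
\item[(i)] all diameters are nondegenerate;
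\item[(ii)] $\dot w(t,e)\neq\dot w(t,e')$ whenever $e,e'\in E_t$ and $e\neq\pm e'$.
\end{itemize}
\end{lemma}

\begin{proof}
We add to $h$ an element $p$ of a finite dimensional space $\mathcal P$ of polynomials in $\nu$, $\cos2\pi t$ and $\sin2\pi t$. If the degree is large, the choice of $p$ prescribes the $3$-jets of $w$ at any two points $(t,e)$ and $(t,e')$ with $e\neq\pm e'$.

Suppose that $e$ is a degenerate maximum of $w(t,\cdot)$. Then $e$ is a critical point, $\Hess w$ annihilates a unit vector $\xi\in T_eS$, and the third derivative of $w$ along the great circle tangent to $\xi$ vanishes. These are $2d-1$ independent affine conditions on $p$, while $(t,e,\xi)$ ranges over a manifold of dimension $2d-2$.

Suppose that (ii) fails. Then $e$ and $e'$ are critical points with equal values of $w$ and of $\dot w$. These are $2d$ independent affine conditions, while $(t,e,e')$ ranges over a manifold of dimension $2d-1$.

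In both cases the bad $p$ lie in a smooth image of a manifold of dimension $\dim\mathcal P-1$. They therefore have measure zero.
\end{proof}

Consider a table satisfying (i) and (ii). We call $\theta$ a \emph{crossing} if $Q_\theta$ has more than one diameter. For $t$ near $\theta$, the diameters of $Q_t$ are among the continuations, as local maxima, of those of $Q_\theta$. By (ii) the lengths of these continuations have distinct derivatives. So there are finitely many crossings in $\T$, and at each of them
\begin{equation}\label{eq:kink}
\dot D(\theta-0)=\min_{e\in E_\theta}\dot w(\theta,e)<\max_{e\in E_\theta}\dot w(\theta,e)=\dot D(\theta+0).
\end{equation}
The same description shows that a small perturbation which leaves $E_\theta$ unchanged at every crossing preserves (i), (ii) and the set of crossings.

\subsection{Nondegenerate connections}

In this subsection $h$ is a static table, all of whose diameters are nondegenerate. The set $E$ is then finite. We write $\dist(\nu,\nu')$ for the distance from the pair $(\nu,\nu')$ to the set of diameters. We have
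\begin{equation}\label{eq:quad}
C^{-1}\dist(\nu,\nu')^2\leq1-\ell(\nu,\nu')/D\leq C\dist(\nu,\nu')^2 .
\end{equation}
The \emph{defect} of a sequence is
\[
\Def_h(\nu)=\sum_{n\in\Z}\big(1-\ell(\nu_n,\nu_{n+1})/D\big).
\]
For $a,b\in E$ let $\mathcal S(a,b)$ be the set of sequences with $\nu_n=(-1)^na$ for $n\ll0$ and $\nu_n=(-1)^nb$ for $n\gg0$. Let $\beta(h;a,b)$ be the infimum of the defect over $\mathcal S(a,b)$.

Let $\cH$ be the Hilbert space of real power series $R=\sum R_\alpha x^\alpha$ on $\R^d$ with $\|R\|^2=\sum\alpha!\,R_\alpha^2<\infty$. It contains the polynomials, and $|R(x)|\leq\|R\|e^{|x|^2/2}$ for $x\in\mathbb{C}^d$. Hence restriction to $S$ maps $\cH$ continuously into each of the spaces $\cB$. Every bounded sequence in $\cH$ has a subsequence which converges weakly, and with all derivatives on $S$. Our perturbations will be the functions on $S$ of the form $\chi R$, where
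\begin{equation}\label{eq:chi}
\chi(\nu)=\prod_{e\in E}(1-\nu\cdot e)^2 .
\end{equation}
The factor $\chi$ is positive off $E$ and vanishes to fourth order on $E$.

\begin{lemma}\label{lem:connect}
Let $a,b\in E$ and $a\neq b$; the case $b=-a$ is allowed. There are $R\in\cH$ of arbitrarily small norm such that
\begin{enumerate}
\item the table $h+\chi R$ has the same $D$ and $E$ as $h$, and its diameters are nondegenerate;
\item it has a chain from $a$ to $b$, in which every connection has defect at most $\beta(h;a,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell_R$ and $\Def_R$ for the length and the defect in the table $h+\chi R$. For $\|R\|\leq1$ we have
\[
|\ell_R-\ell_0|(\nu,\nu')\leq|\nabla(\chi R)(\nu)|+|\nabla(\chi R)(\nu')|\leq C\|R\|\dist(\nu,\nu')^3 .
\]
So there is an $r>0$ such that the first claim, and (\ref{eq:quad}) with a uniform constant, hold for $\|R\|\leq r$. Note that $\ell_R(\nu,\nu')$ is convex in $R$, being the norm of an affine function.

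\medskip\noindent\emph{Step 1. A joint minimization.}
Fix a large $K$, and take a minimizing sequence $(\nu^k,R_k)$ for
\[
\Psi(\nu,R)=\Def_R(\nu)+K\|R\|^2,\qquad\nu\in\mathcal S(a,b),\quad\|R\|\leq r .
\]
Since $\inf\Psi\leq\beta:=\beta(h;a,b)$, we may assume that $\|R_k\|^2\leq(\beta+1)/K$. This is as small as we wish, and in particular we may assume that $\|R_k\|\leq r/2$. Along a subsequence $R_k$ converges on $S$, with all derivatives, to some $R\in\cH$ which obeys the same bound.

Fix $r_0>0$, less than a third of the least distance between points of $E$. Call an index $n$ \emph{bad} for $\nu^k$ if $\dist(\nu^k_n,\nu^k_{n+1})\geq r_0$. By (\ref{eq:quad}) the number of bad indices is bounded. On an interval without bad indices, $(-1)^n\nu_n^k$ stays within $r_0$ of a single point of $E$. Bad indices exist because $a\neq b$.

After passing to a subsequence, the bad indices form a fixed number of clusters of bounded size, whose mutual distances tend to infinity. We may also assume that the points $a=a_0,a_1,\dots,a_j=b$ of $E$ attached to the complementary intervals do not depend on $k$. Shift the $i$-th cluster to the vicinity of zero by an even shift, and take a limit point $\nu$. By Fatou's lemma $\Def_R(\nu)\leq\beta$. It follows from (\ref{eq:quad}) that $(-1)^n\nu_n$ tends to $a_{i-1}$ at $-\infty$ and to $a_i$ at $+\infty$. The sequence $\nu$ has a bad index, so it does not run along a diameter.

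It remains to prove that each such $\nu$ is a frozen orbit of $h+\chi R$, and that it is nondegenerate.

\medskip\noindent\emph{Step 2. The limit is an orbit with pairwise distinct terms.}
The defect of $\nu$ cannot be lowered by changing finitely many terms, or by deleting an even number of consecutive terms. Otherwise the same modification of $\nu^k$, which stays in $\mathcal S(a,b)$, would take $\Psi$ below its infimum for large $k$.

If $\nu_n=\nu_{n+1}$, then moving $X(\nu_n)$ off the segment which joins its neighbours increases the length. So consecutive terms are distinct, and minimality gives (\ref{eq:frozen}). Thus $\nu$ is a connection.

Suppose that $\nu_m=\nu_n$ with $m<n$. If $n-m$ is even, we can delete the loop between these indices, so the loop has zero defect. One chord of $\nu$ is then a diameter, and therefore all of them are, which is a contradiction. If $n-m$ is odd, we traverse the loop backwards. The new sequence has the same defect, so it is also minimal and is an orbit. It agrees with $\nu$ up to the index $m$, and hence everywhere. This gives $\nu_{m+i}=\nu_{n-i}$ for $0\leq i\leq n-m$. The two middle terms of the loop then coincide, which is again a contradiction.

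\medskip\noindent\emph{Step 3. A second order inequality.}
Let $\xi$ be a finitely supported variation of $\nu$, let $R'\in\cH$, and put $P=\chi R'$ and $\nu_n(s)=\exp_{\nu_n}(s\xi_n)$. Define
\[
F(s)=\sum_n\ell_{R+sR'}\big(\nu_n(s),\nu_{n+1}(s)\big),
\]
where the sum runs over the chords with an endpoint in the support of $\xi$.

For small $s$ we compare $(\nu^k,R_k)$ with two competitors. In them $R_k$ is replaced by $R_k\pm sR'$, and $\nu_n^k$ is replaced by $\nu_n(\pm s)$ on the support of $\xi$. The average of their values of $\Psi$ is at least $\Psi(\nu^k,R_k)-o(1)$. In this average the penalty has increased by $Ks^2\|R'\|^2$. By convexity, the contribution of the chords which do not occur in $F$ has not increased. Letting $k\to\infty$ we obtain
\[
\tfrac12\big(F(s)+F(-s)\big)-F(0)\leq DKs^2\|R'\|^2,
\]
so $F''(0)\leq2DK\|R'\|^2$.

The number $F''(0)$ has three parts. The second derivative in the direction $\xi$ is $-\cQ(\xi)$. The second derivative in the direction $R'$ is nonnegative. The mixed derivative, which is counted twice, is the derivative in the direction $\xi$ of
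\[
\sum_nv_n\cdot\big(\nabla P(\nu_{n+1})-\nabla P(\nu_n)\big).
\]
After summation by parts it equals $\sum\nabla P(\nu_n)\cdot\zeta_n+\sum z_n\cdot\nabla^2P(\nu_n)\xi_n$. The last sum vanishes, because $z_n$ is parallel to $\nu_n$ and $\nabla^2P(\nu_n)\nu_n=0$. We conclude that
\begin{equation}\label{eq:second}
2\sum_n\nabla(\chi R')(\nu_n)\cdot\zeta_n\leq\cQ(\xi)+2DK\|R'\|^2 .
\end{equation}
Since $\nu$ has finite defect, $\sum(\chi+|\nabla\chi|)(\nu_n)<\infty$. So (\ref{eq:second}) extends by continuity to all square summable $\xi$.

\medskip\noindent\emph{Step 4. Nondegeneracy.}
Taking $R'=0$ in (\ref{eq:second}) gives $\cQ\geq0$. The forms $q_n$ are uniformly positive definite for large $|n|$, so $\cQ$ differs from a coercive form by one of finite rank. It is therefore enough to prove that every square summable Jacobi field $\xi$ is zero.

For such a field $\cQ(\xi)=0$. Applying (\ref{eq:second}) to all its multiples gives
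\[
\sum_n\nabla(\chi R')(\nu_n)\cdot\zeta_n=0
\]
for all polynomials $R'$, and then by density for all $R'\in C^1(S)$.

The points $\nu_n$ are distinct and accumulate only on $E$. If $\nu_n\notin E$, we can thus choose $R'$ so that $\nabla(\chi R')$ takes any prescribed value in $\R^d$ at $\nu_n$ and vanishes at all other points of the orbit. Hence $\zeta_n=0$, and (\ref{eq:jacobi}) gives $\xi_n=0$. Only finitely many $\nu_n$ belong to $E$. So $\xi$ has two consecutive zero terms, and $\xi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:generic}}

Let $h$ be as in Lemma \ref{lem:sard}. We approximate it by tables which satisfy the assumptions of Theorem \ref{th:main}.

Lemma \ref{lem:connect} can be applied at finitely many times $\theta_j$ at once. If it gives the perturbation $P_j(\nu)$ for $h(\theta_j,\cdot)$, we add $\sum\psi_j(t)P_j(\nu)$ to $h$. Here $\psi_j$ is a fixed trigonometric polynomial which equals one at $\theta_j$ and zero at the other $\theta_i$. This perturbation is arbitrarily small, both in $\cB$ and in $C^\infty$.

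\medskip\noindent\textbf{Case 1. There is a crossing.}
Let $\Theta$ be the set of crossings, and choose $e(t)$ continuously on each component of $\T\setminus\Theta$. Apply Lemma \ref{lem:connect} at each $\theta\in\Theta$ with $a=e(\theta-0)$ and $b=e(\theta+0)$. The new table has the same crossings and the same limits $e(\theta\pm0)$. It therefore has a route.

Fix one crossing $\theta$, and set $\theta_+=\theta_-=\theta$. Let $\Gamma_+$ be the reversed transition, from $b$ to $a$, followed by the transition from $a$ to $b$. Let $\Gamma_-$ consist of the same two chains in the other order. By (\ref{eq:dotw}) and (\ref{eq:kink}), for every $e\in E_\theta$
\[
\gamma(\theta+0,e,-e)=\dot D(\theta+0)-\dot w(\theta,e)\geq0,
\]
and the inequality is strict for $e=a$.

By exponential convergence, each connection contributes to $G_N^+$ the sum of the gains of its two limit diameters, multiplied by $N$, plus a bounded term. Since $\Gamma_+$ visits $a$, we get $G_N^+(\Gamma_+)\to+\infty$. In the same way $\gamma(\theta-0,e,-e)\leq0$, with strict inequality for $e=b$, so $G_N^-(\Gamma_-)\to-\infty$. Theorem \ref{th:main} applies.

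\medskip\noindent\textbf{Case 2. The diameter is unique at all times.}
The same is then true for all nearby tables. Call a connection from $e$ to $-e$ a \emph{flip}, and denote its total gain by $G=\sum_{n\in\Z}\gamma(t,\nu_n,\nu_{n+1})$. We need nondegenerate flips with gains of both signs. A small perturbation cannot reverse a large gain, so the times have to be chosen with care.

\medskip\noindent\emph{Step 1. The choice of times.}
Put $\beta_h(t)=\beta(h(t,\cdot);e,-e)$, where $E_t=\{\pm e\}$. This number depends continuously on $h(t,\cdot)\in C^3(S)$. Indeed, given a convergent sequence of bodies, we can rotate them by rotations tending to the identity so that they all have the same $E$. The functions $1-\ell/D$ then have the same nondegenerate zeros. They converge uniformly, and in $C^2$ near these zeros, so their ratios to the limit function tend uniformly to one.

There are distinct $\theta_\pm\in\T$ and $r>0$ such that
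\begin{equation}\label{eq:sides}
\beta_h(\theta_++s)\geq\beta_h(\theta_+),\qquad\beta_h(\theta_--s)\geq\beta_h(\theta_-)\qquad\text{for }0\leq s\leq r .
\end{equation}
If $\beta_h$ is constant this is clear. Otherwise let $\theta_+$ be a minimum point, and let $\theta_-$ be the first time after a maximum point at which $\beta_h=(\max\beta_h+\min\beta_h)/2$.

Apply Lemma \ref{lem:connect} at $\theta_+$ and at $\theta_-$, with $b=-a$. A chain from $a$ to $-a$ must contain a flip. We obtain tables $h_k$, which converge to $h$ in $\cB$ and in $C^\infty$, such that $h_k$ has a nondegenerate flip at time $\theta_\pm$ with defect at most $\beta_h(\theta_\pm)$. Let $G_{k,\pm}$ be the gains of these flips.

\medskip\noindent\emph{Step 2. The gains almost have the right signs.}
We claim that
\begin{equation}\label{eq:almost}
\liminf_{k\to\infty}G_{k,+}\geq0,\qquad\limsup_{k\to\infty}G_{k,-}\leq0 .
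\end{equation}
We prove the first inequality; the second is symmetric. In this step $\theta=\theta_+$, the sequence $\nu$ is the flip, and $\ell$, $D$, $e$ and $X$ refer to $h_k$.

Decreasing $r$ if necessary, choose rotations $O(t)$ for $t\in[\theta,\theta+r]$ with $O(\theta)=\mathrm{Id}$ and $O(t)e(\theta)=e(t)$. We can choose them smooth, with bounds uniform in $k$. Put
\[
f(t)=\sum_{n\in\Z}y(t,\nu_n,\nu_{n+1}),\qquad y(t,\mu,\mu')=1-\ell\big(t,O(t)\mu,O(t)\mu'\big)/D(t).
\]
For every $t$, the function $y(t,\cdot,\cdot)$ vanishes together with its gradient at the diameters of time $\theta$. Hence $\dot y$ and $\ddot y$ are $O(\dist^2)$ near these diameters. They are bounded elsewhere, including near $\mu=\mu'$. Indeed, the vector $X(t,O\mu')-X(t,O\mu)$ has length comparable to $|\mu-\mu'|$, and its time derivatives are at most of this order. It follows from (\ref{eq:quad}) that $|f''|\leq Cf(\theta)\leq C\beta_h(\theta)$, with $C$ independent of $k$.

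In $f'(\theta)$ the terms coming from $\dot O$ cancel in pairs by (\ref{eq:frozen}). The remaining terms are $-\partial_t(\ell/D)=\gamma/D$. Thus $f'(\theta)=G_{k,+}/D(\theta)$.

Replacing the distant terms of the sequence $O(t)\nu_n$ by their limits shows that $f(t)\geq\beta_{h_k}(t)$. For fixed $s\in(0,r]$, the continuity of $\beta$ and (\ref{eq:sides}) now give
\[
f(\theta+s)\geq\beta_h(\theta+s)-o(1)\geq\beta_h(\theta)-o(1)\geq f(\theta)-o(1)\qquad\text{as }k\to\infty .
\]
By Taylor's formula $\liminf_kG_{k,+}\geq-Cs$. Since $s$ is arbitrary, (\ref{eq:almost}) follows.

\medskip\noindent\emph{Step 3. The last perturbation.}
Let $\chi_\pm$ be the function (\ref{eq:chi}) for the time $\theta_\pm$. Choose trigonometric polynomials $\psi_\pm$ which vanish at both $\theta_+$ and $\theta_-$, and satisfy $\psi_\pm'(\theta_\pm)=\mp1$ and $\psi_\pm'(\theta_\mp)=0$. For small $\alpha>0$ consider
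\[
h_{k,\alpha}=h_k+\alpha\big(\psi_+(t)\chi_+(\nu)+\psi_-(t)\chi_-(\nu)\big).
\]
The frozen bodies at the times $\theta_\pm$ are unchanged, and so are the two flips. The numbers $\dot D(\theta_\pm)$ are unchanged as well, because $\chi_\pm$ vanishes on $E_{\theta_\pm}$. By (\ref{eq:gain}) the gain of the flip at $\theta_\pm$ changes by
\[
\pm\alpha\sum_nv_n\cdot\big(\nabla\chi_\pm(\nu_{n+1})-\nabla\chi_\pm(\nu_n)\big)=\pm\alpha\sum_n|z_n|\,\chi_\pm(\nu_n).
\]

The last sum has a positive lower bound which does not depend on $k$. To see this, fix a small neighbourhood of the diameter. A flip has to leave it, and we consider the last chord $(\nu_n,\nu_{n+1})$ before the first exit. The frozen billiard maps are uniformly Lipschitz near the diameter, so the distance from this chord to the diameter is bounded below. One of $\chi_\pm(\nu_n)$ and $\chi_\pm(\nu_{n+1})$ is therefore bounded below, while $|z_n|$ and $|z_{n+1}|$ are close to $2$.

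By (\ref{eq:almost}), for fixed $\alpha$ and large $k$ the table $h_{k,\alpha}$ has a nondegenerate flip with positive gain at $\theta_+$, and one with negative gain at $\theta_-$. Let $\Gamma_\pm$ consist of this flip and its shift by one, in the order which starts at the required orientation. Then $G_N^\pm(\Gamma_\pm)$ converges to twice the gain of the flip.

Finally take $\Theta=\{\theta_+,\theta_-\}$, and choose $e(t)$ continuously on $\T\setminus\{\theta_+\}$. The transition at $\theta_-$ is empty. The transition at $\theta_+$ is empty if the orientation returns to itself after one period, and otherwise it is the flip or its shift. So $h_{k,\alpha}$ satisfies the assumptions of Theorem \ref{th:main}. It is arbitrarily close to $h$ in $\cB$ when $\alpha$ is small and $k$ is large.

\medskip
In both cases $h$ is a limit of tables to which Theorem \ref{th:main} applies. The union of the neighbourhoods given by that theorem is the required open and dense set.\ \rule{0.5em}{0.5em}

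\appendix

\section{Proof of Lemma \ref{lem:shadow}}\label{app:shadow}

We use the coordinates $\nu_n=\exp_{\mu_n}\xi_n$, and write $y_n=(t_n,\sigma_n)$. All constants depend only on $h$ and $c$.

Let $H$ be the matrix of the form in Definition \ref{def:pseudo}(iii), acting on $(\xi_1,\dots,\xi_{m-1})$. It is symmetric and block tridiagonal, and $c\leq H\leq C_0$ for some $C_0>c$. In the series
\[
H^{-1}=C_0^{-1}\sum_{j\geq0}(\mathrm{Id}-H/C_0)^j
\]
the terms with $j<|n-k|$ do not contribute to the entry $(n,k)$. This gives the well known bound (compare \cite{DMS})
\[
\|(H^{-1})_{nk}\|\leq c^{-1}q^{|n-k|},\qquad q=1-c/C_0 .
\]
Fix $\lambda\in(q,1)$. Suppose that positive weights satisfy $b_k\leq\lambda^{-|n-k|}b_n$ for all $n,k$. Then, with respect to the norm $\max|\xi_n|/b_n$, the operator $H^{-1}$ has norm at most
\[
C_1=c^{-1}\sum_{j\in\Z}(q/\lambda)^{|j|} .
\]

We regard the left hand side of (\ref{eq:fast}) as a covector in the chart at $\mu_n$, and write it as
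\[
-(H\xi)_n+r_n(\xi_{n-1},\xi_n,\xi_{n+1},y_{n-1}).
\]
When $\xi_m\neq0$ we include in $(H\xi)_{m-1}$ the corresponding off-diagonal term of the Hessian. The remainder has three properties.
\begin{itemize}
\item[(R1)] $|r_n(0,0,0,y)|\leq C_2\delta_n$. This follows from Definition \ref{def:pseudo}(ii), since $|[t]_n-\tau_n|\leq\delta_n$ and $\eps_{n-1}\leq\rho\leq\delta_n$.
\item[(R2)] On any set $|\xi_j|=O(\delta)$, the Lipschitz constant of $r_n$ in $\xi$ tends to zero with $\delta$, uniformly in $n$ and $y$. This follows from (\ref{eq:zero}) and the uniform continuity of the derivative of $\Phi$.
\item[(R3)] $r_n$ is Lipschitz in $y$ with a uniform constant. Indeed, $t\mapsto[t]_n$ is $1$-Lipschitz and $\sigma\mapsto\min(e^{-\sigma},\rho)$ is $\rho$-Lipschitz.
\end{itemize}

To prove part 1, take the weights $b_n=2C_1C_2\max_k\lambda^{|n-k|}\delta_k$. Consider the compact convex set of sequences with $|\xi_n|\leq b_n$, $\xi_0=0$ and $\xi_m=0$. For such a sequence, (\ref{eq:slow}) determines $y(\xi)$, which depends continuously on $\xi$. By (R1) and (R2), for small $\delta$,
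\[
|r_n|\leq C_2\delta_n+o(1)\,b_n\leq b_n/C_1 .
\]
So the map $\xi\mapsto H^{-1}r(\xi,y(\xi))$ takes this set into itself. By Brouwer's theorem it has a fixed point, which is the required solution.

To prove part 2, put
\[
A=\max_{n\leq m}\lambda^{n-m}|\xi_n-\xi'_n|,\qquad B=\max_{n\leq m}\lambda^{n-m}\big(|t_n-t_n'|+|\sigma_n-\sigma_n'|\big).
\]
Both solutions satisfy the same equations (\ref{eq:fast}) for $0<n<m$, and $|\xi_m-\xi_m'|=O(\delta)$. We subtract these equations and use the weights $b_n=\lambda^{m-n}$. By (R2) and (R3),
\[
A\leq C\delta+o(1)A+CB .
\]
The increment in (\ref{eq:slow}) is Lipschitz in $(y_n,\xi_n,\xi_{n+1})$ with constant $C\rho$, and $y_0=y_0'$. Summing a geometric series we get
\[
B\leq C\rho\,(A+B).
\]
For small $\delta_*$ these two inequalities give $A=O(\delta)$ and $B=O(\rho\delta)$. In particular $B\leq\rho$.\ \rule{0.5em}{0.5em}

\section{Proof of Lemma \ref{lem:upper}}\label{app:upper}

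Let $x_0(t)$ be the average of $X(t,\cdot)$ over $S$. It is an interior point of $Q_t$, so $(X-x_0)\cdot\nu\geq r_0$ for some $r_0>0$. At a collision $V^+-V^-=-k\nu$ with $k\geq0$. By (\ref{eq:law}) the energy $|V|^2/2$ changes by $-k\dot h$, while $(x-x_0)\cdot V$ decreases by at least $r_0k$. Put
\[
\mathcal L=\tfrac12|V|^2+\frac{\max|\dot h|}{r_0}\,\big(x-x_0(t)\big)\cdot V+A,
\]
where the constant $A$ is so large that $\mathcal L$ is comparable to $1+|V|^2$. Then $\mathcal L$ does not increase at collisions, and $\dot{\mathcal L}\leq C\mathcal L$ between them. The lemma follows from Gronwall's inequality.\ \rule{0.5em}{0.5em}

\end{document}
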